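\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\TM}{\mathsf M}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\title[Dimension-free volume inequalities]{Dimension-free volume inequalities for zonoids and convex bodies have no computable complete system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Heine--Shephard problem asks for a complete system of inequalities for the volume polynomials of $n$ convex bodies. In each fixed dimension such a system can be listed by an algorithm. We study the inequalities that hold in all dimensions at once, as the Brunn--Minkowski inequality does. We prove that when $n$ exceeds an absolute constant, no algorithm lists a complete system of these, either for zonoids or for general convex bodies. We also prove that the optimal constant in a multiplicative inequality between volumes of Minkowski sums cannot be computed, even within a factor of two. The proofs combine the theorem $\mathrm{MIP}^*=\mathrm{RE}$ with a stability theorem for the Brunn--Minkowski inequality that tolerates volume errors $e^{o(d)}$.
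\end{abstract}

\maketitle

\section{Introduction}

For convex bodies $K_1,\dots,K_n\subset\R^d$, the volume of $x_1K_1+\dots+x_nK_n$ is a polynomial in $x_1,\dots,x_n\ge0$. Its normalized coefficients are the mixed volumes of the bodies. Heine \cite{He} and Shephard \cite{Sh} asked for a complete system of inequalities for these polynomials, and gave one for $(n,d)=(3,2)$ and for $n=2$, respectively. Averkov, von Dichter, Richard and Soprunov \cite{ADRS} took up the question for zonoids. They found new inequalities by computer and argued that further progress would depend on algorithms.

In a fixed dimension, algorithms do suffice. Folkerts \cite{Fo} recently constructed, for all $n$ and $d$, a computable sequence of inequalities that describes the volume polynomials of convex bodies, with an effective rate of convergence. He also showed that no finite system exists for $n,d\ge3$, and that exact membership is undecidable for $n\ge25$, $d\ge3$.

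Many of the inequalities in actual use, however, do not refer to a particular dimension. Write $\rho(K)=\Vol_d(K)^{1/d}$. The Brunn--Minkowski inequality reads $\rho(K+L)\ge\rho(K)+\rho(L)$. The Pl\"unnecke--Ruzsa inequality of Bobkov and Madiman \cite{BoM} reads
\[
\rho(A)\,\rho(A+B+C)\le 3\,\rho(A+B)\,\rho(A+C).
\]
It was conjectured in \cite{FMMZ} that for zonoids the constant $3$ can be replaced by $1$, and this was disproved in \cite{Sk}. One would like to have a complete system of such dimension-free inequalities, or at least a procedure that approximates their optimal constants. We show that neither exists.

\subsection{Summary of the results}
For $K=(K_1,\dots,K_n)$ and $x\in\Q_{\ge0}^n$ put $\rho_K(x)=\rho(\sum x_iK_i)$. This is the $d$-th root of the volume polynomial. Call a class $\cA$ of convex bodies \emph{admissible} if every centered ellipsoid, in every dimension, is a Hausdorff limit of its members. Zonotopes, zonoids, centrally symmetric bodies and all convex bodies are admissible classes. Let $\Omega(n,\cA)$ be the closure, under pointwise convergence, of the set of functions $\rho_K$, where $K$ runs over the $n$-tuples from $\cA$ in all dimensions.

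By an \emph{inequality} we mean a non-strict polynomial inequality with rational coefficients in finitely many values $\rho_K(x)$. We also allow finite conjunctions and disjunctions of these. A set of inequalities is a \emph{complete system} if its solution set is $\Omega(n,\cA)$. Complete systems exist because $\Omega(n,\cA)$ is closed.

\begin{Th}\label{T:system}
There is an absolute constant $n_0$ such that, for every $n\ge n_0$ and every admissible class $\cA$, no algorithm lists a complete system for $\Omega(n,\cA)$.
\end{Th}

The list may be infinite, and the algorithm may depend on $n$ and $\cA$.

A \emph{monomial} is an expression $R(K)=\prod_j\rho_K(x^{(j)})^{a_j}$ with integers $a_j$ of sum zero. Let $c(R,\cA)$ be the infimum of $R(K)$ over all tuples from $\cA$, in all dimensions, for which every $\rho_K(x^{(j)})$ is positive. It is the largest $c$ such that
\[
\prod_j\Vol_d\bigl(x^{(j)}_1K_1+\dots+x^{(j)}_nK_n\bigr)^{a_j}\ge c^{\,d}\qquad\text{for all }d.
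\]

\begin{Th}\label{T:constant}
From a Turing machine $\TM$ and an integer $T\ge2$ one can compute a monomial $R_{\TM,T}$ such that, for every admissible $\cA$,
\begin{enumerate}
\item if $\TM$ halts, then $c(R_{\TM,T},\cA)=1$ for all $T$;
\item if $\TM$ does not halt, then $c(R_{\TM,T},\cA)\to\infty$ as $T\to\infty$.
\end{enumerate}
In particular, no algorithm computes $c(R,\cA)$ from $R$ within a factor of two.
\end{Th}

\begin{Cor}\label{C:ZFC}
For every consistent, recursively axiomatized extension of ZFC there is a monomial $R$ such that $R\ge2$ holds for all convex bodies in all dimensions, but the theory does not prove this even for zonoids.
\end{Cor}

Unlike the undecidability theorem of \cite{Fo}, these results rule out approximation, and so they have no analogue in a fixed dimension.

\subsection{Connection to systems of projections}
The theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY} turns the halting problem into a question about approximate solutions of equations $P+P'+P''=I$ in orthogonal projections. It has been used to prove uncomputability in other settings, such as the capacity of Gaussian networks \cite{Net}. Encodings of undecidable problems by approximate subspace arrangements appear in \cite{KY}.

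A solution gives convex bodies: take Euclidean balls in the ranges of the projections. The difficulty is the converse. Volumes do not see a scalar product, and the bodies may be arbitrary. We show that near-equality in two elementary inequalities forces a common Euclidean structure, given by a covariance matrix, along with orthogonal projections (Sections \ref{S:stab} and \ref{S:split}). This relies on the thin-shell theorem of Klartag and Lehec \cite{KL2}. The link between thin shells and Brunn--Minkowski stability is due to Eldan and Klartag \cite{EK}; we need a version in which the volume deficit may be as large as $e^{o(d)}$. Section \ref{S:const} proves Theorem \ref{T:constant}. In Section \ref{S:fixed} we store an arbitrary system of equations in a fixed number of bodies and prove Theorem \ref{T:system}.

\section{Preliminaries}

A convex body is a non-empty compact convex set. If $K$ has interior points, $\Cov K$ denotes the covariance matrix of the uniform distribution on $K$. A body or a random vector is \emph{isotropic} if it is centered and has covariance $I$. We write $N(K,L)$ for the least number of translates of $L$ that cover $K$. The letters $c,C,C'$ denote positive absolute constants.

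\subsection{Two deficits}
For $T>1$ define
\[
\beta(K,L)=\log\frac{\rho(K+L)^2}{4\rho(K)\rho(L)},\qquad
\sigma_T(K,L)=\log\frac{\rho(TK+L)\,\rho(K+TL)}{T\rho(K+L)^2}.
\]
We have $\beta\ge0$ by the Brunn--Minkowski inequality. We have $\sigma_T\ge0$ by the Cauchy--Schwarz inequality, as mixed volumes are non-negative, and $\sigma_T=0$ when $K$ and $L$ lie in complementary subspaces. Both deficits are invariant under invertible linear maps. Since constant factors can be absorbed into the Minkowski coefficients, $e^\beta$ and $e^{\sigma_T}$ are monomials.

\subsection{Sequences of matrices}
Most objects below are terms of a sequence along which $d\to\infty$, and we suppress the index. A sequence of $d\times d$ matrices is \emph{null} if, for each $\delta>0$, only $o(d)$ singular values exceed $\delta$. It is \emph{tight} if the upper limit of the fraction of singular values exceeding $t$ tends to $0$ as $t\to\infty$. By the singular value inequalities for sums and products, the tight sequences form an algebra in which the null sequences are an ideal. We write $X\equiv Y$ if $X-Y$ is null. A sequence $X$ that is bounded in operator norm is null if and only if $\tr X^\top X=o(d)$.

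For positive definite $S,S'$ write $S\gtrsim S'$ if, for each $\delta>0$, the inequality of quadratic forms $S\ge(1-\delta)S'$ holds on a subspace of codimension $o(d)$. This relation is transitive and invariant under changes of coordinates. Write $S\approx S'$ if it holds in both directions, that is, if $S'^{-1/2}SS'^{-1/2}\equiv I$. If $S\approx S'$ and one of them is tight, then $S\equiv S'$.

Projections are always orthogonal. A \emph{resolution} is a finite family of projections with sum $I$; its members are then mutually orthogonal. We use a standard rounding lemma.

\begin{Lem}\label{L:round}
Let $m$ be fixed and let $A_1,\dots,A_m$ be symmetric with $A_i^2\equiv A_i$ and $\sum A_i\equiv I$. Then $A_i\equiv Q_i$ for a resolution $Q_1,\dots,Q_m$.
\end{Lem}

\begin{proof}
Replacing $A_i$ by its spectral projection for $[1/2,\infty)$, we may assume that it is a projection. Then
\[
\sum_{i\ne j}\|A_iA_j\|_{HS}^2=\tr\Bigl(\bigl(\textstyle\sum A_i\bigr)^2-\sum A_i\Bigr)=o(d),
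\]
so $A_iA_j\equiv0$ for $i\ne j$. Hence $Y=\sum jA_j$ satisfies $f(Y)\equiv\sum f(j)A_j$ for every polynomial $f$. Taking $f(t)=\prod(t-j)$ shows that all but $o(d)$ eigenvalues of $Y$ are within $o(1)$ of $\{1,\dots,m\}$. Assign each eigenvalue to a nearest $j$, and let $Q_j$ be the corresponding spectral projection. Taking for $f$ the Lagrange polynomials gives $Q_j\equiv A_j$.
\end{proof}

\subsection{Ellipsoids}
For positive semidefinite $A$ let $E(A)=\sqrt d\,A^{1/2}B_2^d$, where $B_2^d$ is the unit ball. Then $\rho(E(I))\to\sqrt{2\pi e}$. Comparing support functions gives
\begin{equation}\label{e:sum}
E\Bigl(\sum_{i=1}^n x_i^2A_i\Bigr)\subset\sum_{i=1}^n x_iE(A_i)\subset\sqrt n\,E\Bigl(\sum_{i=1}^n x_i^2A_i\Bigr).
\end{equation}
We use three known theorems.

\begin{Th}\label{T:known}
\begin{enumerate}
\item[(a)] \textup{(Thin shell \cite{KL2})} Every isotropic log-concave random vector $X$ in $\R^k$ satisfies $\Var|X|^2\le Ck$.
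\item[(b)] \textup{(Slicing \cite{KL1})} Every isotropic convex body $K$ satisfies $c\le\rho(K)\le C$.
\item[(c)] \textup{(Regular $M$-ellipsoids \cite{Pi})} For every convex body $K\subset\R^d$ with interior points there is a positive definite $A=A(K)$ such that, for all $t\ge1$,
\[
N\bigl(K-K,\,tE(A)\bigr)\le e^{Cd/t},\qquad N\bigl(E(A),\,t(K-K)\bigr)\le e^{Cd/t}.
\]
\end{enumerate}
\end{Th}

We fix a choice of $A(K)$ for each body, and replace it by $gA(K)g^\top$ when a linear map $g$ is applied. Part (c) with $t=1$, the inclusions \eqref{e:sum} and the Rogers--Shephard inequality $\rho(M-M)\le4\rho(M)$ give
\begin{equation}\label{e:det}
\log\rho\Bigl(\sum_{i=1}^n x_iK_i\Bigr)=\frac1{2d}\log\det\Bigl(\sum_{i=1}^nx_i^2A_i\Bigr)+O(1),\qquad A_i=A(K_i).
\end{equation}
The error depends only on $n$. By \eqref{e:sum}, the formula also holds for possibly degenerate ellipsoids $K_i=E(A_i)$, provided that the determinant is non-zero.

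\begin{Lem}\label{L:inertia}
Let $K_1,K_2,K_3$ have interior points, and suppose that $B=K_1+K_2+K_3$ has $\Cov B=I$. Then the eigenvalues $\lambda$ of $A=\sum A(K_i)$ satisfy $\sum|\log\lambda|=O(d)$. In particular, $A$ and $A^{-1}$ are tight.
\end{Lem}

\begin{proof}
By Theorem \ref{T:known}(b) and \eqref{e:det}, $\sum\log\lambda=O(d)$. By Markov's inequality, half of the volume of $B$ lies in a translate of $E(2I)$. Also $N(B,E(3A))\le e^{3Cd}$. So some translates of $E(2I)$ and $E(3A)$ intersect in volume at least $e^{-O(d)}$. By the Brunn--Minkowski inequality the same holds for $E(2I)\cap E(3A)$, which is contained in $E(5\min(A,I))$. Thus $\sum\log\min(\lambda,1)\ge-O(d)$.
\end{proof}

The next lemma follows from the convolution argument of Rogers and Shephard \cite{RS}.

\begin{Lem}\label{L:diff}
For $a,b>0$ we have $\rho(aK-bK)\le(\sqrt a+\sqrt b)^2\rho(K)$.
\end{Lem}

\begin{proof}
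We may assume that $\rho(K)>0$. Let $m=\sqrt{ab}$. If $z=ax-by$ with $x,y\in K$, then $(a+m)K\cap(z+(b+m)K)$ contains $ax+mK$. Integrating the volume of this intersection over $z$ gives $m\,\rho(aK-bK)\le(a+m)(b+m)\rho(K)$.
\end{proof}

\subsection{Systems of triples}\label{S:triples}
A \emph{system of triples} is a finite non-empty list of triples $e=(e_1,e_2,e_3)$ of variables, with repetitions allowed. A \emph{solution} assigns to each variable $v$ a projection $P_v$ on some $\R^m$, $m\ge1$, so that $P_{e_1}+P_{e_2}+P_{e_3}=I$ for every $e$. An \emph{approximate solution} is a sequence of assignments of projections with $P_{e_1}+P_{e_2}+P_{e_3}\equiv I$.

With auxiliary variables, triples express other relations. The triple $(z,z,o)$ forces $P_z=0$. The triple $(u,v,w)$, with $w$ new, says that $P_uP_v=0$. Adding $(w,w',z)$ says that $P_{w'}=P_u+P_v$, and $(w',z,z)$ says that $P_{w'}=I$. So we can require that any finite family is a resolution. By Lemma \ref{L:round}, these relations hold modulo null sequences in an approximate solution.

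\begin{Th}[\cite{JNVWY}]\label{T:MIP}
From a Turing machine $\TM$ one can compute a system of triples $S_\TM$ that has a solution if $\TM$ halts, and has no approximate solution otherwise.
\end{Th}

\begin{proof}
The main theorem of \cite{JNVWY} computes a finite nonlocal game. If $\TM$ halts, the game has a perfect finite-dimensional synchronous strategy. Otherwise its entangled value is at most $1/2$. Call $(x,a,y,b)$ \emph{losing} if the questions $x,y$ are asked with positive probability and the answers $a,b$ are rejected. By the tracial description of synchronous strategies \cite{PSSTW}, we obtain the following alternative.

If $\TM$ halts, there are resolutions $(P^x_a)_a$ of some $\mathbb C^m=\R^{2m}$, one for each question $x$, with $P^x_aP^y_b=0$ for all losing quadruples. If $\TM$ does not halt, then any resolutions of any $\R^d$ satisfy $\sum_{\text{losing}}\tr(P^x_aP^y_b)\ge d/2$.

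Let $S_\TM$ express the relations of the first case. By Lemma \ref{L:round}, an approximate solution would give resolutions for which the last sum is $o(d)$.
\end{proof}

\section{Stability of the covariance in the Brunn--Minkowski inequality}\label{S:stab}

In this section and the next, the given bodies have interior points.

\begin{Th}\label{T:stab}
If $\beta(K,L)\to0$, then $\Cov K\approx\Cov L$.
\end{Th}

We will deduce this from the case of nested bodies. We start with a lower deviation bound. The passage from the thin-shell theorem to such bounds by Gaussian tilts is due to Brazitikos and Milman \cite{BM}. We include a proof of the form that we need.

\begin{Lem}\label{L:dev}
Let $X$ be an isotropic log-concave vector in $\R^k$, let $z\in\R^k$ and $0<\delta<1$. If an event $\mathcal U$ satisfies $\mathbb E\bigl(|X-z|^2\mid\mathcal U\bigr)\le(1-\delta)k$, then $\mathbb P(\mathcal U)^2\le(2/\delta)e^{-c\delta^3k}$.
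\end{Lem}

\begin{proof}
Take an independent copy $(X',\mathcal U')$. The vector $Y=(X-X')/\sqrt2$ is even, isotropic and log-concave, and $\mathbb E(|Y|^2\mid\mathcal U\cap\mathcal U')\le(1-\delta)k$. By Markov's inequality,
\[
p:=\mathbb P\bigl(|Y|^2\le(1-\delta/2)k\bigr)\ge(\delta/2)\,\mathbb P(\mathcal U)^2 .
\]
Tilt the law of $Y$ by $e^{-t|y|^2}$, and let $\Sigma_t$ be the covariance of the resulting probability measure. Then $\tr\Sigma_t$ decreases in $t$, so it is at most $k$, and
\[
\frac{d}{dt}\log\det\Sigma_t=-\Cov_t\bigl(|y|^2,\langle\Sigma_t^{-1}y,y\rangle\bigr).
\]
The first function on the right has variance at most $2k/t$, by the Brascamp--Lieb variance inequality. The second has variance at most $Ck$, by Theorem \ref{T:known}(a). Integration gives
\[
\tr\Sigma_t\ge k+\log\det\Sigma_t\ge k(1-C'\sqrt t).
\]
Since $\mathbb Ee^{-t|Y|^2}=\exp(-\int_0^t\tr\Sigma_s\,ds)$, we obtain $p\le\exp(-kt(\delta/2-C'\sqrt t))$. Take $\sqrt t=\delta/(4C')$.
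\end{proof}

\begin{Prop}\label{P:nested}
If $K\subset H$ and $\rho(K)/\rho(H)\to1$, then $\Cov K\approx\Cov H$.
\end{Prop}

\begin{proof}
\emph{Step 1: $\Cov K\gtrsim\Cov H$.} Make $H$ isotropic and fix $\delta$. Let $F$ be spanned by the eigenvectors of $\Cov K$ with eigenvalues below $1-\delta$. Apply Lemma \ref{L:dev} to the projection onto $F$ of a uniform point of $H$, and to the event that this point lies in $K$. The event has probability $e^{-o(d)}$, so $\dim F=o(d)$.

\emph{Step 2: an intermediate body.} Now make $K$ isotropic. Write $\Vol K=e^{-\varepsilon d}\Vol H$ and put
\[
\kappa=(\varepsilon+d^{-1/2})^{1/2}\to0,\qquad G=\conv\bigl(K\cup(1-\kappa)H\bigr)\subset H .
\]
Step 1, applied to $(1-\kappa)H\subset G$, gives $\Cov H\gtrsim\Cov G$. It remains to prove $\Cov G\gtrsim I$.

A point of $G$ has the form $(1-s)y+s(1-\kappa)h$ with $y\in K$, $h\in H$ and $0\le s\le1$. It lies in $K+\kappa H$ if $s\le\kappa$, and in $(1-\kappa^2)H$ otherwise. Hence
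\begin{equation}\label{e:rest}
\Vol\bigl(G\setminus(K+\kappa H)\bigr)\le e^{-\kappa^2d}\Vol H\le e^{-\sqrt d}\Vol G .
\end{equation}

\emph{Step 3: $\Cov G\gtrsim I$.} Let $\Pi$ be the spectral projection of $\Cov G$ for the eigenvalues below $1-\delta$, let $k$ be its rank, and let $b$ be the barycenter of $G$. By Markov's inequality and \eqref{e:rest}, the set
\[
U=\{x\in G\cap(K+\kappa H):|\Pi(x-b)|^2\le(1-\delta/2)k\}
\]
eventually has volume at least $(\delta/4)\Vol K$. Put $r=\sqrt\kappa$. A point $y+\kappa h$ of $U$, with $y\in K$ and $h\in H$, lies in $z+(1+r)K$ for every $z$ in $\kappa h-rK$, which is a subset of $\kappa H-rH$. Averaging over $z\in\kappa H-rH$ and using Lemma \ref{L:diff}, we find $z$ with
\[
\Vol\bigl(U\cap(z+(1+r)K)\bigr)\ge\frac{r^d\,\Vol K\,\Vol U}{(\sqrt r+\sqrt\kappa)^{2d}\Vol H}\ge e^{-o(d)}\Vol K .
\]
So, for $X$ uniform in $K$, the event $z+(1+r)X\in U$ has probability $e^{-o(d)}$. On this event, the squared distance from $\Pi X$ to $\Pi(b-z)/(1+r)$ is at most $(1-\delta/2)k$. Lemma \ref{L:dev} gives $k=o(d)$.
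\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stab}]
Assume that $0\in K\cap L$ and $\rho(K)\rho(L)=1$. The function $f(s)=\rho((1-s)K+sL)$ is concave, with $f(0)f(1)=1$ and $f(1/2)\to1$. Therefore $f(0)$, $f(1)$ and $\max f$ all tend to $1$. The body $H=\conv(K\cup L)$ is covered by the $d$ bodies $\frac{d-j}dK+\frac{j+1}dL$ with $0\le j<d$. Thus $\Vol H\le ed(\max f)^d$, and $\rho(H)\to1$. Apply Proposition \ref{P:nested} to $K\subset H$ and to $L\subset H$.
\end{proof}

\section{Almost direct sums and orthogonal projections}\label{S:split}

If an isotropic body is a direct sum, its summands lie in orthogonal subspaces, and doubling a summand multiplies the covariance on its subspace by $4$. We prove an approximate form of this fact. For $B=K_1+K_2+K_3$, let $B^{(i)}$ be the sum with $K_i$ omitted.

\begin{Th}\label{T:split}
Suppose that $\Cov B\equiv I$, that $T\to\infty$, and that $\sigma_T(K_i,B^{(i)})=O(1)$ for $i=1,2,3$. Then there are a resolution $P_1,P_2,P_3$ and tight sequences $Y_i$ such that
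\[
\Cov(B+K_i)\equiv I+3P_i,\qquad P_i\equiv Y_i\,A(K_i)^{1/2}.
\]
\end{Th}

\begin{proof}
Applying the map $(\Cov B)^{-1/2}\equiv I$, we may assume that $\Cov B=I$. By Lemma \ref{L:inertia}, the matrix $A=\sum A(K_i)$ and its inverse are tight. In Steps 1--3 we replace all bodies by their images under $g=A^{-1/2}$, and translate them so that $0\in K_i$. Their matrices $A_i=gA(K_i)g$ then have sum $I$.

\emph{Step 1: subspaces.} Let $\lambda$ run over the eigenvalues of $A_i$. By \eqref{e:det},
\[
\sigma_T(K_i,B^{(i)})=\frac1{2d}\sum_\lambda\log\Bigl(1+\lambda(1-\lambda)(T-T^{-1})^2\Bigr)+O(1).
\]
As $T\to\infty$, this forces $A_i^2\equiv A_i$. Lemma \ref{L:round} gives a resolution $Q_i\equiv A_i$.

\emph{Step 2: negligible bodies.} Call a sequence of convex bodies $W$ \emph{negligible} if $N(W,rE(I))=e^{o(d)}$ for every fixed $r>0$. Sums and projections of negligible sequences are negligible.

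The matrix $(I-Q_i)A_i(I-Q_i)$ is null and at most $I$, so the ellipsoid $(I-Q_i)E(A_i)$ is negligible. For every fixed $t\ge1$, the body $(I-Q_i)(K_i-K_i)$ is covered by $e^{Cd/t}$ translates of $t$ times this ellipsoid, so it is negligible too. Hence so are
\[
W=\sum_i(I-Q_i)(K_i-K_i)\qquad\text{and}\qquad\widehat W=\sum_iQ_iW\supset W .
\]

We claim that if $W'$ is negligible and $M\supset B$ is a convex body, then
\begin{equation}\label{e:negl}
\rho(M+W')/\rho(M)\to1 .
\end{equation}
Fix $t\ge1$. The ball $E(I)\subset\sum E(A_i)$ is covered by $e^{3Cd/t}$ translates of $t(M-M)$. Taking $r=t^{-2}$, we cover $W'$ by $e^{3Cd/t+o(d)}$ translates of $(M-M)/t$. By Lemma \ref{L:diff}, the upper limit of the ratio in \eqref{e:negl} is at most $e^{3C/t}\bigl(\sqrt{1+1/t}+\sqrt{1/t}\bigr)^2$. Let $t\to\infty$.

\emph{Step 3: a product body.} Put $H=\sum_iQ_i(K_i+2W)$. For $t\in\{1,2\}^3$ let $B(t)=\sum t_iK_i$ and $Q(t)=\sum t_iQ_i$. Since $0\in K_i$, we have
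\[
B(t)\subset\sum t_iQ_iK_i+2W\subset Q(t)H\subset\sum t_iQ_iK_i+4\widehat W\subset B(t)+6\widehat W .
\]
By \eqref{e:negl} and Proposition \ref{P:nested}, $\Cov B(t)\approx Q(t)\,\Gamma\,Q(t)$, where $\Gamma=\Cov H$. The body $H$ is a Cartesian product, so $\Gamma$ commutes with each $Q_i$. Therefore
\[
\Cov B\approx\Gamma,\qquad\Cov(B+K_i)\approx\Gamma+3\Gamma Q_i .
\]

\emph{Step 4: the original coordinates.} Put $D=g^{-1}\Gamma g^{-1}$ and $D_i=g^{-1}\Gamma Q_ig^{-1}$. Undoing $g$, we get $D\equiv I$ and $\Cov(B+K_i)\approx D+3D_i$. The matrices $P_i=D^{-1/2}D_iD^{-1/2}$ are positive semidefinite, their sum is $I$, and their ranks add up to $d$. So they form a resolution. Also $D_i\equiv P_i$, which gives the first assertion. Finally,
\[
P_i\equiv D_i=DgQ_ig^{-1}\equiv gA_ig^{-1}=A^{-1}A(K_i),
\]
and $Y_i=A^{-1}A(K_i)^{1/2}$ is tight because $A(K_i)\le A$.
\end{proof}

\section{Many bodies: uncomputability of optimal constants}\label{S:const}

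Let $S$ be a system of triples, with first triple $e^0$. Attach a body $K_v$ to each variable, and put $B_e=K_{e_1}+K_{e_2}+K_{e_3}$. Define
\[
F_{S,T}=\sum_{e,f}\beta(B_e,B_f)+\sum_{e,f}\ \sum_{v\in e\cap f}\beta(B_e+K_v,B_f+K_v)+\sum_e\sum_{i=1}^3\sigma_T\bigl(K_{e_i},B_e^{(i)}\bigr).
\]
All terms are non-negative, and $\exp F_{S,T}$ is a monomial.

\begin{Prop}\label{P:dict}
\begin{enumerate}
\item[(a)] Take a solution of $S$ on $\R^m$, and let $P_v$ be the induced projections on $\R^d=\R^m\otimes\R^k$. Put $\alpha_v=\tr P_v/d$ and $K_v=E(\alpha_vP_v)$. Then, as $k\to\infty$, we have $\rho(B_e)\to\sqrt{2\pi e}$ for all triples, and $F_{S,T}\to0$ for every $T$.
\item[(b)] Suppose that the bodies $K_v$ have interior points, $\Cov B_{e^0}=I$, $T\to\infty$ and $F_{S,T}\to0$. Then $S$ has an approximate solution with $P_v\equiv Y_vA(K_v)^{1/2}$ for some tight $Y_v$.
\end{enumerate}
\end{Prop}

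\begin{proof}
(a) The body $K_v$ is the ball of radius $\sqrt{\alpha_vd}$ in the range of $P_v$. Its volume in that subspace is $(2\pi e)^{\alpha_vd/2}e^{o(d)}$. So $B_e$ is an orthogonal product contained in $E(I)$, and $\rho(B_e)/\rho(E(I))\to1$. It follows that $\beta(B_e,B_f)\to0$. For $v\in e$ we have $B_e+K_v=(I+P_v)B_e$, so the terms of the second sum also tend to $0$, by linear invariance. The terms of the third sum vanish.

(b) By Theorem \ref{T:stab}, $\Cov B_e\equiv I$ for all $e$. Theorem \ref{T:split} gives resolutions $(P_{e,i})_i$ with $\Cov(B_e+K_{e_i})\equiv I+3P_{e,i}$. If $e_i=f_j$, then Theorem \ref{T:stab} gives $P_{e,i}\equiv P_{f,j}$. Let $P_v$ be any one of the $P_{e,i}$ with $e_i=v$.
\end{proof}

When applying (b) we use two reductions. Adding a small ball to every body produces interior points and changes any finitely many values of $\rho_K$ arbitrarily little. Replacing every body by its $k$-th Cartesian power leaves $\rho_K$ unchanged, so we can always arrange that $d\to\infty$.

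\begin{proof}[Proof of Theorem \ref{T:constant}]
Let $S=S_\TM$ and $R_{\TM,T}=\exp(TF_{S,T})\ge1$. If $\TM$ halts, Proposition \ref{P:dict}(a) and admissibility give $c(R_{\TM,T},\cA)=1$.

Suppose that $\TM$ does not halt. By Proposition \ref{P:dict}(b) and Theorem \ref{T:MIP}, there is no sequence of tuples with $T\to\infty$ and $F_{S,T}\to0$. So there is $\varepsilon>0$ such that, for all large $T$, we have $F_{S,T}\ge\varepsilon$ for all convex bodies in all dimensions. Then $c(R_{\TM,T},\cA)\ge e^{\varepsilon T}$.

An algorithm that computes $c(R,\cA)$ within a factor of two would output a value above $2$ for some $R_{\TM,T}$ exactly when $\TM$ does not halt. But the non-halting machines cannot be enumerated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:ZFC}]
If $\TM$ halts, then ZFC proves that it halts, and hence refutes the statement ``$R_{\TM,T}\ge2$ for all zonoids'' for each $T$. If $\TM$ does not halt, then for some $T$ the inequality $R_{\TM,T}\ge2$ is true for all convex bodies. If the corollary failed, a search through all proofs would therefore enumerate the non-halting machines.
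\end{proof}

\section{A fixed number of bodies: no computable complete system}\label{S:fixed}

We now apply Proposition \ref{P:dict} to one fixed system $S_0$. The dependence on the machine is moved into incidences between subspaces, which twelve further bodies display at different scales.

\subsection{The system $S_0$ and patterns}
A \emph{reflection} is a symmetric matrix with square $I$. We represent a reflection $a$ by the two variables $(I\pm a)/2$. The relation ``$a$ and $b$ commute and $a'=\pm ab$'', with a given sign, can be expressed by triples as in Section \ref{S:triples}: introduce the resolution into four joint eigenspaces, and write each of the six variables as a sum of two of its members.

The Mermin--Peres square \cite{Me} is a $3\times3$ array of reflections $a_{ij}$. In each row and column the first two entries commute and the third is their product, except that in the last column it is minus their product. The two expressions for $a_{33}$ give $a_{11}a_{21}a_{12}a_{22}=-a_{11}a_{12}a_{21}a_{22}$, so $a_{12}$ and $a_{21}$ anticommute. Conversely, let $r,s$ be anticommuting reflections, and let $X,Z$ be anticommuting reflections of $\R^2$. Then $a_{11}=I\otimes X$, $a_{12}=r\otimes I$, $a_{21}=s\otimes I$, $a_{22}=I\otimes Z$ extend to such a square.

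Let $S_0$ describe a projection $p_0$, a resolution $p_1,p_2,p_3$, the complements $I-p_j$, and four Mermin--Peres squares. Denote the entries $a_{12},a_{21}$ of the $k$-th square by $r_k,s_k$. In an approximate solution we have $r_ks_k\equiv-s_kr_k$.

Consider six resolutions $(\Pi^j_1,\dots,\Pi^j_\ell)$ of $\R^d$, $1\le j\le6$, in which zero members are allowed. For an \emph{interval} $J=(j,a,b)$, where $1\le a\le b\le\ell$, put $\Pi_J=\Pi^j_a+\dots+\Pi^j_b$. A \emph{pattern} consists of a number $\ell$ and finitely many conditions of the forms
\[
\text{(i) }\ \Pi_{J'}\Pi_J=\Pi_J,\qquad\text{(ii) }\ P_v\Pi_J=0,\qquad\text{(iii) }\ \sum_Jm_J\tr\Pi_J=md,
\]
where $v$ is a variable of $S_0$ and $m_J,m$ are integers. A \emph{realization} is a solution of $S_0$ together with six resolutions satisfying the conditions. An \emph{approximate realization} is an approximate solution of $S_0$ together with projections $\Pi_J$, one for each interval, that satisfy (i) and (ii) modulo null sequences and (iii) up to $o(d)$. No other relation between these $\Pi_J$ is assumed.

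\begin{Prop}\label{P:pattern}
From a system of triples $S$ one can compute a pattern with the following properties. If $S$ has a solution, the pattern has a realization. If the pattern has an approximate realization, $S$ has an approximate solution.
\end{Prop}

\begin{proof}
\emph{The pattern.} List every triple twice, and number the triples $1,\dots,N$. Call the pairs $(e,i)$ \emph{slots}. Let $\mu_1=\{(1,2),(3,4),\dots\}$ and $\mu_2=\{(2,3),\dots,(N,1)\}$; these are perfect matchings of the triples. Every variable occupies an even number of slots. Arranging these slots in a cycle and taking alternate pairs gives perfect matchings $\mu_3,\mu_4$ of the set of all slots.

For $k\le4$, the $k$-th resolution has two consecutive members $\Pi^\pm_\pi$ for each pair $\pi\in\mu_k$, which form an interval $\Pi_\pi$. The fifth has members $\Pi_{e,i}$ in lexicographic order, and the three slots of $e$ form an interval $\Pi_e$. The first member of the sixth is called $\Delta$. We take $\ell=3N$ and leave the remaining members unnamed. Writing $X\le Y$ for $YX=X$, we impose:
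\begin{enumerate}
\item $N\tr\Pi_e=N\tr\Delta=d$, \ $\Pi_{e,i}\le\Pi_e$, \ $\Pi_{e,i}\le p_i$, \ $\sum_i\tr\Pi_{e,i}=\tr\Pi_e$;
\item $\Pi_1\le p_0$, and $\Pi_e\le I-p_0$ for $e\ne1$;
\item for $\pi=(\xi,\eta)\in\mu_k$, each of $\Pi_\xi,\Pi_\eta,\Pi_\pi^\pm$ is $\le\Pi_\pi$, and
\begin{gather*}
\Pi_\xi\le\tfrac12(I+s_k),\qquad\Pi_\eta\le\tfrac12(I-s_k),\qquad\Pi_\pi^\pm\le\tfrac12(I\pm r_k),\\
\tr\Pi_\xi+\tr\Pi_\eta=\tr\Pi_\pi^++\tr\Pi_\pi^-=\tr\Pi_\pi;
\end{gather*}
\item $\Delta\le\frac12(I+r_k)$ for all $k$.
\end{enumerate}
The comparisons with variables of $S_0$ are of type (ii), since their complements are variables too.

\emph{Realization.} Take a solution of $S$ on $\R^m$, and let $f_1,\dots,f_N$ be the standard basis of $\R^N$. On $\R^N\otimes\R^m$ let $\Pi_{e,i}$ project onto $f_e\otimes\operatorname{Im}P_{e_i}$. Put $p_0=\Pi_1$ and $p_i=\sum_e\Pi_{e,i}$. For $(\xi,\eta)\in\mu_k$, the ranges of $\Pi_\xi$ and $\Pi_\eta$ are $f_e\otimes V$ and $f_{e'}\otimes V$ with the same $V$. Let $s_k$ be $1$ on the first and $-1$ on the second, and let $r_k$ exchange $f_e\otimes w$ with $f_{e'}\otimes w$ for $w\in V$. Let $\Pi^\pm_\pi$ project onto $(f_e\pm f_{e'})\otimes V$, and let $\Delta$ project onto $(\sum f_e)\otimes\R^m$. Then (1)--(4) hold, and $r_k$ anticommutes with $s_k$. After tensoring with $\R^2$ we can complete the four squares.

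\emph{Approximate solution.} We use the following observation: a bounded symmetric sequence that is idempotent modulo null sequences and has trace $o(d)$ is null. In an approximate realization, (1) and (3) therefore give
\[
\Pi_e\equiv\sum_i\Pi_{e,i},\qquad\Pi_\pi\equiv\Pi_\xi+\Pi_\eta\equiv\Pi_\pi^++\Pi_\pi^- .
\]
Hence $r_k\Pi_\pi\equiv\Pi^+_\pi-\Pi^-_\pi\equiv\Pi_\pi r_k$ and $s_k\Pi_\pi\equiv\Pi_\xi-\Pi_\eta$. Since $r_ks_k\equiv-s_kr_k$, we obtain
\begin{equation}\label{e:swap}
r_k\Pi_\xi r_k\equiv\Pi_\eta\qquad\text{for }(\xi,\eta)\in\mu_k .
\end{equation}
By (2), $\Pi_1\Pi_e\equiv0$ for $e\ne1$. By \eqref{e:swap}, conjugation by words in $r_1,r_2$ permutes the $\Pi_e$ transitively. So they are pairwise orthogonal modulo null sequences, and (1) gives $\sum_e\Pi_e\equiv I$.

For a triple or a slot $\xi$, put $X_\xi=N\Delta\Pi_\xi\Delta$. By (4) and \eqref{e:swap}, $X_\xi\equiv X_\eta$ for all matched pairs. Thus, modulo null sequences, $X_{e,i}$ depends only on the variable $e_i$, and all $X_e$ coincide. Since $\sum_e X_e\equiv N\Delta$, we get $X_e\equiv\Delta$.

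Fix $e$ and let $U=\sqrt N\,\Pi_e\Delta$. Then $U^\top U\equiv\Delta$, and the observation applied to $\Pi_e-UU^\top$ gives $UU^\top\equiv\Pi_e$. Therefore the matrices $X_{e,i}\equiv U^\top\Pi_{e,i}U$ are idempotent modulo null sequences, and $\sum_iX_{e,i}\equiv\Delta$. Restrict them to the range of $\Delta$, which has dimension $d/N+o(d)$. Lemma \ref{L:round} turns them into an approximate solution of $S$.
\end{proof}

\subsection{Reading a pattern from volumes}
Let $n_0$ be the number of variables of $S_0$ plus twelve. Name the bodies $K_v$, for the variables $v$ of $S_0$, and $L_j^\pm$, for $1\le j\le6$. If $n>n_0$, the remaining bodies are not used, and we take them to be $\{0\}$ in constructions. Let $B=B_{e^0}$. Given a pattern and an integer $T\ge2$, put
\[
M_J=T^{-2b-1}L_j^++T^{2a-1}L_j^-\qquad\text{for }J=(j,a,b).
\]
The \emph{test bodies based at $J$} are $M_J$ itself, $M_J+M_{J'}$ for each condition $\Pi_{J'}\Pi_J=\Pi_J$, and $M_J+TK_v$ for each condition $P_v\Pi_J=0$. Put
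\[
\omega(M)=\log\frac{T\rho(B+M)}{\rho(B+TM)} .
\]
Let $C_0$ be a sufficiently large absolute constant with $e^{C_0}$ an integer. Let $\cE_T$ be the following list of conditions:
\begin{enumerate}
\item[(E1)] $0\le\rho_K(x)\le T^{2\ell}\sum x_i$ for all $x\in\Q^n_{\ge0}$;
\item[(E2)] $\rho(B_e)=1$ for all triples $e$ of $S_0$, and $F_{S_0,T}=0$;
\item[(E3)] $\sigma_T(B,M)\le C_0$ and $|\omega(M)-\omega(M_J)|\le C_0$ for each $J$ and each test body $M$ based at $J$;
\item[(E4)] $\bigl|\sum m_J\,\omega(M_J)-m\log T\bigr|\le C_0\sum|m_J|$ for each condition (iii).
\end{enumerate}
After we exponentiate and clear denominators, this is a computable list of inequalities. Each sum of bodies that occurs in (E2)--(E4) has some $B_e$ as a summand. So no denominator vanishes at a point of $\Omega(n,\cA)$ that satisfies the list.

\begin{Prop}\label{P:read}
If the pattern has a realization, then for every $T$ some point of $\Omega(n,\cA)$ satisfies $\cE_T$. Conversely, if such a point exists for every $T$, then the pattern has an approximate realization.
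\end{Prop}

\begin{proof}
In both directions we attach a positive semidefinite matrix $A_i$ to the $i$-th body. For a test body $M$ with coefficients $x_i$, put $G(M)=\sum x_i^2A_i$. We will check that, uniformly in $s>0$,
\begin{equation}\label{e:G}
\log\rho(B+sM)=\frac1{2d}\log\det\bigl(I+s^2G(M)\bigr)+O(1),
\end{equation}
with an absolute error bound. With $\lambda$ running over the eigenvalues of $G(M)$, this implies
\begin{align}
\sigma_T(B,M)&=\frac1{2d}\sum_\lambda\log\Bigl(1+\frac{\lambda\,(T-T^{-1})^2}{(1+\lambda)^2}\Bigr)+O(1),\label{e:sig}\\
\omega(M)&=\frac1{2d}\sum_\lambda\log\frac{T^2(1+\lambda)}{1+T^2\lambda}+O(1).\label{e:om}
\end{align}

\emph{From a realization to bodies.} Tensor the realization with $\R^k$. Take
\[
K_v=E(\alpha_vP_v),\qquad L_j^\pm=E\Bigl(\sum_aT^{\pm4a}\Pi^j_a\Bigr),
\]
with $\alpha_v$ as in Proposition \ref{P:dict}(a). Attach to $L_j^\pm$ its defining matrix, and to $K_v$ the matrix $P_v$. For positive semidefinite $X$, the polynomial $\det(X+tP_v)$ has non-negative coefficients and degree at most $\alpha_vd$. So replacing $\alpha_vP_v$ by $P_v$ in \eqref{e:det} changes the determinant by a factor of at most $\alpha_v^{-\alpha_vd}\le e^d$. After these replacements the summands of $B$ contribute $I$, and \eqref{e:G} follows.

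Let $M$ be based at $J$. The form $G(M_J)$ is at most $2T^{-2}$ on the range of $\Pi_J$ and at least $T^2$ on its kernel. By (i) and (ii), the form $G(M)$ is at most $8T^{-2}$ on that range and at least $T^2$ on that kernel. So $G(M)$ has $\tr\Pi_J$ eigenvalues that are at most $8T^{-2}$, and the others are at least $T^2$. By \eqref{e:sig} and \eqref{e:om},
\[
\sigma_T(B,M)=O(1),\qquad\omega(M)=\frac{\tr\Pi_J}d\log T+O(1).
\]
This gives (E3) and (E4), and determines $C_0$. Divide all bodies by $\sqrt{2\pi e}$, and let $k\to\infty$ along a subsequence on which $\rho_K$ converges. The limit lies in $\Omega(n,\cA)$ by admissibility. It satisfies (E2) by Proposition \ref{P:dict}(a), and (E1) because all bodies were contained in $T^{2\ell}E(I)$ before the division.

\emph{From bodies to an approximate realization.} For each $T$ choose bodies with interior points, in a dimension $d\ge T$, that satisfy $F_{S_0,T}\le1/T$ and satisfy (E3) and (E4) up to an additive error $1$. We regard $T$ as the index of the sequence. These conditions are linearly invariant, so we may assume that $\Cov B=I$. Proposition \ref{P:dict}(b) gives an approximate solution $P_v\equiv Y_vA(K_v)^{1/2}$ of $S_0$.

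Attach to each body its matrix from Theorem \ref{T:known}(c), and let $A$ be the sum of the matrices of the three summands of $B$. For every positive semidefinite $G$,
\[
\det\min(A,I)\le\frac{\det(A+G)}{\det(I+G)}\le\det\max(A,I).
\]
So \eqref{e:G} follows from \eqref{e:det} and Lemma \ref{L:inertia}.

For a test body $M$, let $\Pi(M)$ be the spectral projection of $G(M)$ for $[0,1]$. Put $\Pi_J=\Pi(M_J)$. By (E3) and \eqref{e:sig}, for each $\delta>0$ only $o(d)$ eigenvalues of $G(M)$ lie in $[T^{-2+\delta},1]$. Together with \eqref{e:om}, this gives
\begin{equation}\label{e:rank}
\frac{\omega(M)}{\log T}=\frac{\tr\Pi(M)}d+o(1),\qquad\tr\bigl(G(M)\Pi(M)\bigr)=o(d).
\end{equation}
The first relation and (E4) give (iii). The second shows that
\begin{equation}\label{e:dom}
X^{1/2}\,\Pi(M)\equiv0\qquad\text{whenever }X\text{ and }G(M)-X\text{ are positive semidefinite.}
\end{equation}

Let $M$ be based at $J$. As quadratic forms, $I-\Pi_J\le G(M_J)\le G(M)$, so $(I-\Pi_J)\Pi(M)\equiv0$. By (E3) and \eqref{e:rank}, the ranks of $\Pi(M)$ and $\Pi_J$ differ by $o(d)$. Hence $\Pi(M)\equiv\Pi_J$. For $M=M_J+M_{J'}$, taking $X=I-\Pi_{J'}$ in \eqref{e:dom} now gives (i). For $M=M_J+TK_v$, taking $X=A(K_v)$ gives $P_v\Pi_J\equiv Y_vA(K_v)^{1/2}\Pi(M)\equiv0$, which is (ii).
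\end{proof}

\begin{proof}[Proof of Theorem \ref{T:system}]
Suppose that an algorithm lists a complete system $\mathcal I$ for $\Omega(n,\cA)$. Given $\TM$, compute $S_\TM$, its pattern, and the lists $\cE_T$. Run through all $T$ and all finite subsets of $\mathcal I\cup\cE_T$. Test each subset for a real solution by Tarski's algorithm, and stop when one has none.

If $\TM$ halts, then every $\mathcal I\cup\cE_T$ has a solution, by Theorem \ref{T:MIP} and Propositions \ref{P:pattern} and \ref{P:read}. So the search never stops. If $\TM$ does not halt, the same results show that some $\mathcal I\cup\cE_T$ has no solution. The bounds (E1) define a compact product of intervals, and all conditions are closed. So finitely many conditions, together with the bounds on their variables, already have no solution, and the search stops. We have enumerated the non-halting machines, which is impossible.
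\end{proof}

\begin{Rem}
We have not tried to make $n_0$ small. For two convex bodies, Shephard's theorem \cite{Sh} describes the volume polynomials in all dimensions, and we do not know what happens for three. Our results also leave open the dimension-free problem of a different kind in which only boundedly many arguments of the mixed volume vary, as in Shephard's determinantal inequalities.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{ADRS} G. Averkov, K. von Dichter, S. Richard and I. Soprunov, \emph{Mixed volumes of zonoids and the absolute value of the Grassmannian}, arXiv:2404.02842.

\bibitem{BoM} S. Bobkov and M. Madiman, \emph{Reverse Brunn--Minkowski and reverse entropy power inequalities for convex measures}, J. Funct. Anal. 262 (2012), 3309--3339.

\bibitem{BM} S. Brazitikos and E. Milman, \emph{Thin-shell implies small-ball deviation via Gaussian tilts}, arXiv:2608.20816.

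\bibitem{EK} R. Eldan and B. Klartag, \emph{Dimensionality and the stability of the Brunn--Minkowski inequality}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 975--1007.

\bibitem{Fo} C. Folkerts, \emph{The Heine--Shephard problem}, arXiv:2612.47584.

\bibitem{FMMZ} M. Fradelizi, M. Madiman, M. Meyer and A. Zvavitch, \emph{On the volume of the Minkowski sum of zonoids}, J. Funct. Anal. 286 (2024), 110247.

\bibitem{He} R. Heine, \emph{Der Wertvorrat der gemischten Inhalte von zwei, drei und vier ebenen Eibereichen}, Math. Ann. 115 (1938), 115--129.

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{KL1} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem{KL2} B. Klartag and J. Lehec, \emph{Thin-shell bounds via parallel coupling}, arXiv:2507.15495.

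\bibitem{KY} L. K\"uhne and G. Yashfe, \emph{On entropic and almost multilinear representability of matroids}, arXiv:2206.03465.

\bibitem{Me} N. D. Mermin, \emph{Simple unified form for the major no-hidden-variables theorems}, Phys. Rev. Lett. 65 (1990), 3373--3376.

\bibitem{PSSTW} V. Paulsen, S. Severini, D. Stahlke, I. Todorov and A. Winter, \emph{Estimating quantum chromatic numbers}, J. Funct. Anal. 270 (2016), 2188--2222.

\bibitem{Pi} G. Pisier, \emph{A new approach to several results of V. Milman}, J. Reine Angew. Math. 393 (1989), 115--131.

\bibitem{RS} C. A. Rogers and G. C. Shephard, \emph{The difference body of a convex body}, Arch. Math. 8 (1957), 220--233.

\bibitem{Sh} G. C. Shephard, \emph{Inequalities between mixed volumes of convex sets}, Mathematika 7 (1960), 125--138.

\bibitem{Sk} R. Skorupinski, \emph{Zonoid volumes are not log-submodular}, arXiv:2608.07702.

\bibitem{Net} \emph{The uncomputability of Gaussian network capacity}, preprint, arXiv:2612.51166.

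\end{thebibliography}

\end{document}
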